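\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{remark}{Remark}
\newtheorem{claim}{Claim}
\newtheorem*{definition}{Definition}
\newtheorem{cor}{Corollary}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\title[Minimal volume growth of K\"ahler manifolds]{On the minimal volume growth of exact K\"ahler manifolds with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $M$ be a complete K\"ahler manifold of complex dimension $n$ with nonnegative Ricci curvature and exact K\"ahler form. We prove that its geodesic balls of radius $r\geq 1$ about a fixed point have volume at least $cr^{2n/(n+1)}$. The exponent is optimal in every dimension, since it is attained by the Ricci flat metrics of Tian and Yau. No decay of curvature, bound on a potential or finiteness of topology is assumed, and the complex structure need not be integrable. We give applications to complete Calabi-Yau and hyperk\"ahler manifolds.
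\end{abstract}
\maketitle

\section{\bf{Introduction}}

The basic lower bound for the size of an open manifold with nonnegative Ricci curvature is due to Calabi \cite{Ca} and Yau \cite{Y}:

\begin{theorem}[Calabi, Yau]\label{cy}
Let $M$ be a complete noncompact Riemannian manifold with $\Ric\geq 0$, and let $p\in M$. There is $c>0$ such that $\vol B(p,r)\geq cr$ for all $r\geq 1$.
\end{theorem}

For a K\"ahler manifold of complex dimension $n$, Chen and Zhu \cite{CZ} replaced $r$ by $r^n$, assuming that the bisectional curvature is nonnegative and is positive at some point. See also Ni and Tam \cite{NT}. Under a Ricci bound, the K\"ahler condition alone gives no improvement: the product of a cigar with $\mathbb{CP}^{n-1}$ has positive Ricci curvature and linear volume growth.

In that example the K\"ahler class is nonzero on a compact factor. This cannot happen on $\mathbb{C}^n$, or for a metric $\sqrt{-1}\partial\bar\partial u$ obtained from a Monge-Amp\`ere equation. How slowly can the volume grow when the K\"ahler form is exact? The smallest rate that we know from examples is $r^{2n/(n+1)}$. It belongs to the Ricci flat metrics of Tian and Yau \cite{TY} on the complement of a smooth anticanonical divisor in a Fano manifold. So the exponent of Chen and Zhu is false under a Ricci bound, and we are not aware of an earlier lower bound in this generality beyond theorem \ref{cy}. Our main result determines the optimal exponent.

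\begin{theorem}\label{main}
Let $(M,\omega)$ be a connected symplectic manifold of real dimension $2n$ with $\omega$ exact. Let $g$ be a complete metric compatible with $\omega$, for instance a K\"ahler metric with K\"ahler form $\omega$. If $\Ric(g)\geq 0$, then for each $p\in M$ there is $c>0$ such that
$$\vol B(p,r)\geq c\,r^{\frac{2n}{n+1}}\qquad\text{for all } r\geq 1.$$
\end{theorem}

\begin{remark}
The exponent cannot be increased, even for Ricci flat K\"ahler metrics on affine varieties. Exactness cannot be dropped. See section 4. The constant $c$ must depend on the metric, as one sees by scaling.
\end{remark}

\begin{cor}\label{cor1}
Let $M$ be a complex manifold of dimension $n$ with $H^2(M,\mathbb{R})=0$, for example $\mathbb{C}^n$. Then every complete K\"ahler metric on $M$ with $\Ric\geq 0$ has volume growth at least $r^{2n/(n+1)}$.
\end{cor}

\begin{remark}
We do not decide whether the exponent can be improved on $\mathbb{C}^n$ itself, or whether the same bound holds for nonexact K\"ahler forms on Stein manifolds.
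\end{remark}

The end of a Tian-Yau space carries a circle action, generated by the Reeb field of its cross sections. Our proof constructs a substitute for this field on any $M$. Among the primitives $\lambda$ of $\omega$ on a large ball, we choose one for which a vector field $X$ in the direction of $\lambda$, of length roughly $|\lambda|^{1/(n+1)}$, is divergence free. We add the Bochner-Yano formula \cite{Ya} for $X$ to a divergence formula for the Liouville field of $\lambda$. The result is a sum of squares which vanishes on the asymptotic model of the Tian-Yau metrics. Its integral over $B(p,R)$ is bounded above in terms of the volume, and it is bounded below near $p$. As nothing is known about the size of $\lambda$, we truncate the length of $X$ at a level chosen by a continuity argument.

Several ingredients come from elsewhere. Selecting a form in its class by a nonquadratic energy is the nonlinear Hodge theory of Sibner and Sibner \cite{SS}. Second order identities for the associated vector field are familiar in regularity theory, see Cianchi and Maz'ya \cite{CM}. The size of a primitive of the K\"ahler form was introduced as a geometric quantity by Gromov \cite{G}. Our truncated energy has essentially linear growth. In this respect the argument is related to Anderson's use of area minimizing hypersurfaces on manifolds of small volume growth \cite{A}.

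\section{\bf{Preliminary results}}

\begin{definition}
A metric $g$ is compatible with a symplectic form $\omega$ if $\omega(U,W)=g(JU,W)$ for an orthogonal almost complex structure $J$.
\end{definition}

The volume form of a compatible metric is $\omega^n/n!$. Moreover $*\omega=\omega^{n-1}/(n-1)!$, so $\omega$ is closed and coclosed. If $\omega$ is exact, then $M$ is noncompact by Stokes' theorem. We identify $1$-forms with vector fields by $g$, and we write $V(r)=\vol B(p,r)$.

For a vector field $X$ with $\dv X=0$, the Bochner-Yano formula reads
\begin{equation}\label{yano}
\dv(\nabla_XX)=\tr(\nabla X\circ\nabla X)+\Ric(X,X).
\end{equation}
If $\chi$ is smooth with compact support, two integrations by parts give
\begin{equation}\label{parts}
\int\chi\dv(\nabla_XX)=\int\nabla^2\chi(X,X).
\end{equation}

\begin{lemma}\label{cutoff}
Let $M^{2n}$ be complete with $\Ric\geq 0$. For each $R>0$ there is a smooth function $\zeta:M\to[0,1]$, equal to $1$ on $B(p,R)$ and supported in $B(p,2R)$, such that
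$$|\nabla\zeta|\leq \frac{C(n)}{R},\qquad \int|\nabla^2(\zeta^2)|\leq C(n)\frac{V(R)}{R^2}.$$
\end{lemma}
\begin{proof}
Theorem 6.33 of \cite{CC} gives such a cutoff function with $R|\nabla\zeta|+R^2|\Delta\zeta|\leq C(n)$. By the Bochner formula,
$$\int|\nabla^2(\zeta^2)|^2\leq\int(\Delta\zeta^2)^2\leq C(n)R^{-4}V(2R).$$
Now apply the Cauchy-Schwarz inequality and volume comparison.
\end{proof}

The next lemma allows us to exclude parallel vector fields.

\begin{lemma}\label{parallel}
Let $M$ be as in theorem \ref{main}, with $n\geq 2$. If $M$ has a nonzero parallel vector field, then $V(r)\geq cr^2$ for some $c>0$ and all $r\geq1$.
\end{lemma}
\begin{proof}
Let $W$ be parallel of unit length. Contraction with $W$ commutes with the Hodge Laplacian, so this operator annihilates $\iota_W\omega=JW$. Since $|JW|=1$ and $\Ric\geq0$, the Bochner formula shows that $JW$ is parallel. Thus $W$ and $JW$ are commuting Killing fields. They preserve $\omega$, because $\iota_W\omega$ and $\iota_{JW}\omega$ are parallel and hence closed.

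Their flows define a homomorphism $F$ from $\mathbb{R}^2$ to the isometry group. The closure of the image is a connected abelian Lie group $K\times\mathbb{R}^l$, where $K$ is a torus. The induced linear map $\mathbb{R}^2\to\mathbb{R}^l$ has dense image, so $l\leq2$.

Suppose $l=2$. Then $F$ is proper. The isometry group acts properly, so there is $A>0$ with $d(p,F(v)p)\geq2$ whenever $|v|\geq A$. The unit balls about the points $F(v)p$, for $v\in A\mathbb{Z}^2$ with $|v|\leq r$, are disjoint and congruent. They lie in $B(p,r+1)$, which gives the conclusion.

Suppose $l\leq1$. After replacing $W$ by a unit linear combination of $W$ and $JW$, its flow lies in $K$. Averaging over $K$ gives a primitive $\lambda$ of $\omega$ with $\mathcal{L}_W\lambda=0$. Then $d(\lambda(W))=-\iota_W\omega$, so the function $\lambda(W)$ has parallel gradient $-JW$. Hence $M$ is isometric to $\mathbb{R}\times N$, with $JW$ normal to $N$. The form $\iota_{JW}\omega^n=-nW\wedge\omega^{n-1}$ restricts to a volume form on $N$. It is exact, since $W$ is a closed $1$-form and $n\geq2$. So $N$ is noncompact, and theorem \ref{cy} applied to $N$ finishes the proof.
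\end{proof}

\section{\bf{Proof of the main theorem}}

For $n=1$ the statement is theorem \ref{cy}. We therefore assume $n\geq2$. By lemma \ref{parallel}, we may also assume that $M$ has no nonzero parallel $1$-form. Put
$$\alpha=\frac1{n+1},\qquad q=\frac{n+1}{2},\qquad B_1=B(p,1).$$
Thus $2\alpha q=1$, and we must prove $V(R)\geq cR^{2-2\alpha}$ for all large $R$. Unless we say otherwise, $c$ and $C$ denote positive constants depending only on $n$.

\medskip

We begin with pointwise formulas. Let $\lambda$ be a smooth $1$-form on an open set with $d\lambda=\omega$, and put $t=|\lambda|$. As $\nabla\lambda$ never vanishes, the set $\{t=0\}$ has measure zero. Off this set define
$$e=\frac{\lambda}{t},\qquad \nu=-Je,\qquad b=e(t),\qquad \tau=\nu(t),\qquad \nabla^\perp t=\nabla t-be.$$
Write $D(U,W)=\langle\nabla_U\lambda,W\rangle$, and let $S$ be the symmetric part of the restriction of $D$ to $e^\perp$. We have $D(\cdot,e)=dt$ and $D(U,W)-D(W,U)=\omega(U,W)$. Hence, for $U,W\perp e$,
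\begin{equation}\label{blocks}
\begin{aligned}
D(e,e)&=b, & D(U,e)&=U(t),\\
D(e,U)&=U(t)-\langle\nu,U\rangle, & D(U,W)&=S(U,W)+\tfrac12\omega(U,W).
\end{aligned}
\end{equation}
The restriction of $\frac12\omega$ to $e^\perp$ has squared tensor norm $\frac{n-1}{2}$. Define
$$\Gamma=|S|^2+|\nabla t-q\nu|^2=|S|^2+b^2+|\nabla^\perp t-q\nu|^2.$$
By (\ref{blocks}),
\begin{equation}\label{control}
|\nabla\lambda|^2\leq C(1+\Gamma),\qquad |\tau-q|\leq\sqrt\Gamma.
\end{equation}
The smooth vector field $t\nu$ satisfies $\iota_{t\nu}\omega=\lambda$. So $\mathcal{L}_{t\nu}\omega=\omega$ and $\dv(t\nu)=n$. For a function $\psi$ of one variable, it follows that
\begin{equation}\label{liouville}
\dv(\psi(t)\nu)=\frac{\psi}{t}(n-\tau)+\psi'\tau.
\end{equation}

Next we fix the nonlinearity. Choose a smooth function $\Phi$ on $[0,\infty)$ with $\Phi(t)=t$ for $t\leq1$, with $\alpha\leq t\Phi'/\Phi\leq1$, and with $t\Phi'/\Phi=\alpha$ for $t\geq2$. Then $t^\alpha\leq\Phi(t)\leq Ct^\alpha$ for $t\geq1$. Choose also a smooth, concave, nondecreasing function $\theta$, with $\theta(s)=s$ for $s\leq2$ and $\theta$ constant for $s\geq3$. For $T\geq2$ and $0<\epsilon\leq1/T$, set
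$$\varphi(t)=\varphi_{T,\epsilon}(t)=\Phi\big(T\theta(t/T)\big)+\epsilon t,\qquad k(t)=\frac{t\varphi'(t)}{\varphi(t)}.$$
The following properties are immediate:
\begin{equation}\label{k}
0<k\leq1,\qquad k\geq\alpha\ \text{ for } t\leq2T,\qquad k=1\ \text{ for }t\leq1;
\end{equation}
\begin{equation}\label{ell}
\epsilon\leq\varphi'\leq\frac\varphi t\leq2,\qquad \varphi\geq\Phi\ \text{ for }t\leq2T;
\end{equation}
\begin{equation}\label{size}
\varphi\leq CT^\alpha+\epsilon t,\qquad \varphi\leq CT^\alpha\ \text{ for }t\leq2T,\qquad \frac\varphi t\leq CT^{\alpha-1}\ \text{ for }t\geq T.
\end{equation}
Define
$$X=\varphi(t)\,e,\qquad Z=\frac{\varphi(t)^2}{t}\,\nu.$$
Both vector fields are smooth across $\{t=0\}$, since $\varphi/t$ is constant for $t\leq 1$. Finally, put
$$Q=\frac{\varphi^2}{t^2}\,(\Gamma+k-\alpha)\quad\text{on }\{0<t\leq2T\},\qquad Q=0\quad\text{elsewhere}.$$
The function $Q$ is nonnegative and locally bounded. We will estimate its integral from both sides.

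Let $\sigma=\sigma(t)$ be a smooth function with values in $[0,1]$, equal to $1$ for $t\leq T$ and to $0$ for $t\geq2T$, with $|\sigma'|\leq2/T$.

\begin{claim}\label{cl1}
If $\dv X=0$, then $\dv(\nabla_XX+\sigma Z)\geq cQ-CT^{2\alpha-2}$ almost everywhere.
\end{claim}
\begin{proof}
Differentiating $X=(\varphi/t)\lambda$, we find, for any $U$ and for $W\perp e$,
$$\langle\nabla_UX,e\rangle=\frac\varphi t\,kD(U,e),\qquad \langle\nabla_UX,W\rangle=\frac\varphi t\,D(U,W).$$
With (\ref{blocks}), this gives
\begin{equation}\label{trace}
\tr(\nabla X\circ\nabla X)=\frac{\varphi^2}{t^2}\Big(k^2b^2+2k\big(|\nabla^\perp t|^2-\tau\big)+|S|^2-\frac{n-1}2\Big).
\end{equation}
By (\ref{liouville}),
\begin{equation}\label{divZ}
\dv Z=\frac{\varphi^2}{t^2}\big(n+(2k-2)\tau\big).
\end{equation}
The sum of (\ref{trace}) and (\ref{divZ}) is $(\varphi^2/t^2)P$, where
\begin{equation}\label{squares}
\begin{aligned}
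P&=k^2b^2+|S|^2+2k|\nabla^\perp t|^2-2\tau+q\\
&=k^2b^2+|S|^2+2\alpha|\nabla^\perp t-q\nu|^2+2(k-\alpha)|\nabla^\perp t|^2.
\end{aligned}
\end{equation}
The second equality uses $2\alpha q=1$. For $t\leq2T$ we have $\alpha\leq k\leq1$, so $P\geq\alpha^2\Gamma+2(k-\alpha)|\nabla^\perp t|^2$. Since $q^2\leq2|\nabla^\perp t|^2+2\Gamma$, we obtain
\begin{equation}\label{coercive}
P\geq c(\Gamma+k-\alpha)\qquad\text{for }t\leq2T.
\end{equation}

Now apply (\ref{yano}) and $\Ric\geq0$. Where $t\leq T$, the claim follows from (\ref{coercive}). Where $T\leq t\leq2T$, replacing $Z$ by $\sigma Z$ changes $P$ by
$$(\sigma-1)\big(n+(2k-2)\tau\big)+t\sigma'\tau.$$
This is at most $C(1+\sqrt\Gamma)$ in absolute value. So the divergence is at least $cQ-C\varphi^2/t^2$ there. Where $t\geq2T$, only (\ref{trace}) contributes, and it is at least $-C\varphi^2/t^2$ because $|\nabla^\perp t|^2-\tau\geq\tau^2-\tau\geq-\frac14$. In the last two regions $\varphi^2/t^2\leq CT^{2\alpha-2}$ by (\ref{size}).
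\end{proof}

The upper bound holds for a suitable choice of $\lambda$, $T$ and $\epsilon$. To state it, write
$$m=\frac1{\vol B_1}\int_{B_1}\min\Big(\frac tT,1\Big).$$

\begin{prop}\label{upper}
For each $R\geq2$ there are $T\geq R$, $\epsilon\in(0,1/T]$ and a smooth primitive $\lambda$ of $\omega$ on $B(p,2R)$ such that
\begin{equation}\label{up}
\int_{B(p,R)}Q\leq CT^{2\alpha}\frac{V(R)}{R^2}.
\end{equation}
Moreover $m\leq\frac12$, and $m=\frac12$ if $T>R$.
\end{prop}
\begin{proof}
Fix a smooth primitive $\lambda_0$ on $M$ and a smooth bounded connected domain $\Omega$ containing the closure of $B(p,2R)$. Let $\zeta$ be given by lemma \ref{cutoff}. Put
$$\Lambda=\int_\Omega(1+|\lambda_0|^2),\qquad T_*=\max\Big(R,\frac{2\Lambda}{\vol B_1}\Big).$$
Fix $\epsilon\in(0,1/T_*]$ so small that
\begin{equation}\label{eps}
\epsilon\Lambda\sup|\nabla^2(\zeta^2)|\leq \frac{V(R)}{R^2}.
\end{equation}
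For $T\in[R,T_*]$, let $G_T(t)=\int_0^t\varphi_{T,\epsilon}$. We minimize
$$\int_\Omega G_T(|\lambda_0+df|)$$
over functions $f\in W^{1,2}(\Omega)$ of mean zero. The function $\xi\mapsto G_T(|\xi|)$ is smooth, and by (\ref{ell}) the eigenvalues of its Hessian lie in $[\epsilon,2]$. So there is a unique minimizer $f_T$. Put $\lambda_T=\lambda_0+df_T$, and let $X_T$ be the corresponding vector field. The Euler-Lagrange equation is
\begin{equation}\label{el}
\int_\Omega\langle X_T,df\rangle=0\qquad\text{for all }f\in W^{1,2}(\Omega).
\end{equation}
This is a scalar, uniformly elliptic equation in divergence form with smooth data. By the De Giorgi-Nash theorem and Schauder theory \cite[Chapters 4 and 5]{LU}, $f_T$ is smooth in $\Omega$. We need no estimate from this theory. In particular $\dv X_T=0$.

We have $\max(t-1,\epsilon t^2/2)\leq G_T(t)\leq t^2$. Comparison with $f=0$ gives
\begin{equation}\label{energy}
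\int_\Omega|\lambda_T|\leq\Lambda,\qquad \epsilon\int_\Omega|\lambda_T|^2\leq2\Lambda.
\end{equation}
Subtract the equations (\ref{el}) for $T$ and $T'$, and test with $f_T-f_{T'}$. Uniform convexity gives
$$\epsilon\|\lambda_T-\lambda_{T'}\|_{L^2(\Omega)}\leq(\vol\Omega)^{1/2}\sup_t|\varphi_{T,\epsilon}(t)-\varphi_{T',\epsilon}(t)|.$$
Thus $m$ is a continuous function of $T$. By (\ref{energy}), $m\leq\frac12$ at $T=T_*$. Let $T$ be the smallest number in $[R,T_*]$ with $m\leq\frac12$, and take $\lambda=\lambda_T$. This proves the statements about $m$.

It remains to prove (\ref{up}). Write
$$E=\int\zeta^2Q,\qquad H=T^{2\alpha}\frac{V(R)}{R^2},\qquad I=\int\zeta\sigma\frac{\varphi^2}{t}.$$
By (\ref{size}), $|X|^2\leq CT^{2\alpha}+2\epsilon^2t^2$. So (\ref{parts}), lemma \ref{cutoff}, (\ref{eps}) and (\ref{energy}) imply
$$\int\zeta^2\dv(\nabla_XX)\leq CH.$$
We also have $\int\zeta^2\dv(\sigma Z)\leq CI/R$. Since $T\geq R$, we have $T^{2\alpha-2}V(2R)\leq CH$. Multiplying the inequality of claim \ref{cl1} by $\zeta^2$ and integrating, we obtain
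\begin{equation}\label{E}
E\leq CH+\frac{C}{R}I.
\end{equation}

To estimate $I$, apply (\ref{liouville}) to the locally Lipschitz vector field $\sigma\varphi^2\nu$:
$$\dv(\sigma\varphi^2\nu)=\sigma\frac{\varphi^2}{t}\big(n+(2k-1)\tau\big)+\sigma'\varphi^2\tau.$$
Note that $n+(2k-1)q\geq n-q\geq\frac12$. Using (\ref{control}) and (\ref{size}), we get
$$\dv(\sigma\varphi^2\nu)\geq\frac12\sigma\frac{\varphi^2}{t}-CT^\alpha\sqrt Q-CT^{2\alpha-1}.$$
Multiply by $\zeta$ and integrate. As $\sigma\varphi^2\leq CT^{2\alpha}$ and $T\geq R$, this gives
$$I\leq CT^{2\alpha}\frac{V(R)}R+CT^\alpha\sqrt{V(R)E}=CR\big(H+\sqrt{HE}\big).$$
Together with (\ref{E}), we find $E\leq CH+C\sqrt{HE}$. Since $E$ is finite, $E\leq CH$.
\end{proof}

We turn to the lower bound. The next two claims hold for every smooth primitive $\lambda$ on the ball in question and all $T\geq2$, $0<\epsilon\leq1/T$. They do not use the equation $\dv X=0$. Their constants depend on $(M,g,p)$, but not on $\lambda$, $T$ or $\epsilon$. Call a measurable set \emph{large} if its intersection with $B_1$ has volume at least $\frac13\vol B_1$.

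\begin{claim}\label{cl2}
There are $c_1>0$, $\rho\geq1$ and $h_0\geq16$ with the following property. If $h_0\leq h\leq T$ and both $\{t\leq\frac34h\}$ and $\{t\geq\frac14h\}$ are large, then
$$\int_{B(p,\rho)}Q\geq c_1h^{2\alpha}.$$
\end{claim}
\begin{proof}
Otherwise there are primitives $\lambda_i$ on $B(p,i)$ and parameters $T_i$, $\epsilon_i$, $h_i$, with $i\leq h_i\leq T_i$, such that both sets are large and
$$h_i^{-2\alpha}\int_{B(p,i)}Q_i\to0.$$
Put $\mu_i=\lambda_i/h_i$. On the set $\{\frac1{16}\leq|\mu_i|\leq2\}$ we have $1\leq t\leq2T_i$ for $i\geq 16$, and so $\varphi^2/t^2\geq ch_i^{2\alpha-2}$ by (\ref{ell}). By (\ref{control}), on this set
\begin{equation}\label{mu}
|\nabla\mu_i|^2\leq Ch_i^{-2}+Ch_i^{-2\alpha}Q_i.
\end{equation}
Let $\eta$ be a smooth function supported in $[\frac1{16},2]$ and equal to $1$ on $[\frac18,1]$. Define
$$v_i=\eta(|\mu_i|)\mu_i,\qquad s_i=\min\big(1,\max(\tfrac18,|\mu_i|)\big).$$
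These are uniformly bounded. By (\ref{mu}), $\nabla v_i\to0$ and $\nabla s_i\to0$ in $L^2$ on each compact subset of $M$. By Rellich's theorem, along a subsequence $v_i$ converges in $L^2_{loc}(M)$ to a parallel $1$-form $v$, and $s_i$ converges to a constant $s$.

The two largeness conditions force $\frac14\leq s\leq\frac34$. Hence $|\mu_i|\to s$ in measure on $B_1$, and so $|v|=s\neq0$. This contradicts our assumption that $M$ has no nonzero parallel $1$-form.
\end{proof}

\begin{claim}\label{cl3}
Put $L=h_0+1$. There is $c_2>0$ such that, if $T\geq L$ and $\{t\leq h_0\}$ is large, then
$$\int_{B(p,2L)}Q\geq c_2.$$
\end{claim}
\begin{proof}
In this proof the constants may depend on $L$. We may assume that $\lambda$ is defined near the closure of $B(p,2L)$, as it will be in our application. Let $u=t+\frac12d(p,\cdot)$ and $U=\{u<L\}$. Then $U\subset B(p,2L)$. Also $U$ contains $B_1\cap\{t\leq h_0\}$, so $\vol U\geq\frac13\vol B_1$. On $U$ we have $t<L\leq T$, hence $c\leq\varphi/t\leq2$.

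Since $n+(2\alpha-2)q=0$, we can write
$$n+(2k-2)\tau=(2k-2)(\tau-q)+2q(k-\alpha).$$
As $0\leq k-\alpha\leq1$, (\ref{divZ}) gives $|\dv Z|\leq C\sqrt Q$ on $U$. Furthermore $\nu(u)\geq\tau-\frac12\geq1-\sqrt\Gamma$ almost everywhere, because $q\geq\frac32$. Therefore $Z(u)\geq ct-C\sqrt Q$ on $U$.

The function $(L-u)_+$ is Lipschitz with compact support, so
$$\int_UZ(u)=\int_U(L-u)\dv Z.$$
It follows that $\int_Ut\leq C\int_U\sqrt Q$. Where $0<t\leq1$ we have $k=1$, and so $Q\geq1-\alpha$. Thus $1\leq t+C\sqrt Q$ almost everywhere on $U$. We conclude that
$$\vol U\leq C\int_U\sqrt Q\leq C(\vol U)^{1/2}\Big(\int_UQ\Big)^{1/2},$$
and the claim follows.
\end{proof}

We can now finish the proof. Let $R\geq\max(\rho,2L)$, and take $\lambda$, $T$, $\epsilon$ from proposition \ref{upper}. Since $m\leq\frac12$, the set $\{t\leq\frac34T\}$ is large.

Suppose first that $T>R$. Then $m=\frac12$, which implies that $\{t\geq\frac14T\}$ is large as well. Claim \ref{cl2} with $h=T$ and (\ref{up}) give
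$$c_1T^{2\alpha}\leq CT^{2\alpha}\frac{V(R)}{R^2}.$$
So $V(R)\geq C^{-1}c_1R^2$ in this case.

Suppose next that $T=R$. Let $s$ be the smallest number for which $\{t\leq s\}$ is large. Then $s\leq\frac34T$, and $\{t\geq s\}$ is large too. If $s\leq h_0$, we apply claim \ref{cl3}. If $s>h_0$, we apply claim \ref{cl2} with $h=\frac43s$. Either way, (\ref{up}) gives
$$\min(c_1,c_2)\leq\int_{B(p,R)}Q\leq CR^{2\alpha-2}V(R).$$

In both cases $V(R)\geq C^{-1}\min(c_1,c_2)R^{2n/(n+1)}$. After decreasing the constant, this holds for all $R\geq1$. Theorem \ref{main} follows, and corollary \ref{cor1} is a special case of it.\qed

\section{\bf{Applications to complete Calabi-Yau manifolds}}

We first recall the metrics which show that the exponent is sharp.

\begin{prop}[Tian-Yau \cite{TY}; see also \cite{HSVZ}]\label{ty}
Let $Y$ be a Fano manifold of dimension $n\geq2$, and let $\Sigma$ be a smooth anticanonical divisor. Then the affine variety $Y\setminus\Sigma$ carries a complete Ricci flat K\"ahler metric of the form $\sqrt{-1}\partial\bar\partial u$, for which $\vol B(p,r)$ is comparable to $r^{2n/(n+1)}$ as $r\to\infty$.
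\end{prop}

\begin{remark}
These metrics are asymptotic to the Calabi model
$$\omega=d(x\vartheta),\qquad g=x^{n-1}dx^2+x^{1-n}\vartheta^2+xg_\Sigma,\qquad x\to\infty.$$
Here $g_\Sigma$ is Ricci flat, and $\vartheta$ is a connection form on a circle bundle over $\Sigma$ with $d\vartheta=\omega_\Sigma$. The radial distance is $r=x^q/q$. For $\lambda=x\vartheta$ we have $t=qr$ and $\nu=\nabla r$. Also $S=0$, since $\lambda$ is a function times the Killing field which rotates the circle. Thus $\Gamma=0$, and all the squares in (\ref{squares}) vanish when $k=\alpha$.
\end{remark}

On some of these varieties the exactness assumption is automatic. There we can determine the least volume growth among all complete K\"ahler metrics with $\Ric\geq0$.

\begin{cor}
Let $\Sigma\subset\mathbb{CP}^n$ be a smooth hypersurface of degree $n+1$, with $n\geq3$. Every complete K\"ahler metric on $\mathbb{CP}^n\setminus\Sigma$ with $\Ric\geq0$ has volume growth at least $r^{2n/(n+1)}$, and the Tian-Yau metric attains this rate.
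\end{cor}
\begin{proof}
With real coefficients, consider the Gysin sequence
$$H^0(\Sigma)\to H^2(\mathbb{CP}^n)\to H^2(\mathbb{CP}^n\setminus\Sigma)\to H^1(\Sigma).$$
The first map is onto, and $H^1(\Sigma)=0$ by the Lefschetz hyperplane theorem. So $H^2(\mathbb{CP}^n\setminus\Sigma)=0$. Now apply corollary \ref{cor1} and proposition \ref{ty}.
\end{proof}

\begin{remark}
For $2\leq j<n$, the product of a Tian-Yau space of dimension $j$ with a flat complex torus of dimension $n-j$ is Ricci flat, with volume growth $r^{2j/(j+1)}$. The product of a flat cylinder with a torus has linear growth. So theorem \ref{main} fails without exactness for every $n\geq2$, even for Calabi-Yau metrics.
\end{remark}

Read in the opposite direction, theorem \ref{main} says that slow volume growth forces cohomology.

\begin{cor}
Let $(M,g,\omega)$ be a complete K\"ahler manifold of complex dimension $n$ with $\Ric\geq0$, and suppose that
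$$\liminf_{r\to\infty}r^{-\frac{2n}{n+1}}\vol B(p,r)=0.$$
Then $[\omega]\neq0$ in $H^2(M,\mathbb{R})$. If $g$ is hyperk\"ahler, its three K\"ahler classes are linearly independent, and so $b_2(M)\geq3$.
\end{cor}
\begin{proof}
The first statement is theorem \ref{main}. In the hyperk\"ahler case, $a_1\omega_1+a_2\omega_2+a_3\omega_3$ is a K\"ahler form for $g$ whenever $a_1^2+a_2^2+a_3^2=1$. By the first statement, none of these forms is exact.
\end{proof}

\end{document}
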